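\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\rev}{\textsc{Rev}}
\newcommand{\srev}{\textsc{SRev}}
\newcommand{\bvcg}{\textsc{BVCG}}
\newcommand{\vcg}{\textsc{VCG}}
\newcommand{\la}{\textsc{LA}}
\newcommand{\copies}{\textsc{OPT}^{\textsc{Copies}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\mathrm{Ent}}

\begin{document}
\title{Approximation Ratios Below Three for Any Number of\\ Additive or Unit-Demand Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that simple deterministic mechanisms earn more than a third of the optimal Bayesian Incentive Compatible revenue from any number of additive or unit-demand bidders with independent item values. For additive bidders, the better of selling separately and the VCG auction with per-bidder entry fees is a $(1+\pi^2/6)$-approximation. This lowers the ratio of Cai, Devanur and Weinberg~\cite{CDW} from $8$ to $2.645$, and extends the best known single-bidder bound~\cite{Huang} to many bidders with no loss. For unit-demand bidders, we lower their ratio for posted prices from $24$ to $2.96$. For a single unit-demand bidder we obtain $29/12<2.42$, improving the ratio $3$ of Jin and Lu~\cite{JL}.
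\end{abstract}

\section{Introduction}
Revenue-optimal auctions for several items are complicated, but simple ones come within a constant factor when values are independent. Two lines of work established this, one for unit-demand bidders~\cite{CHK,CHMS,CMS} and one for additive bidders~\cite{HN,BILW,Yao}. Cai, Devanur and Weinberg~\cite{CDW} derived both from one dual solution, with ratios $24$ and $8$ against the optimal Bayesian Incentive Compatible (BIC) revenue $\rev$. The single-bidder ratios have since fallen considerably. As far as we know, no better ratios have been stated for many bidders. We bring both below $3$, using the same classes of mechanisms.

\begin{center}
\begin{tabular}{lcc}
\hline
Setting & Previous ratio & This paper\\
\hline
Additive, many bidders & $8$ \cite{CDW} & $1+\pi^2/6<2.645$\\
Additive, one bidder & $1+\pi^2/6$ \cite{Huang} & the same\\
Unit-demand, many bidders & $24$ \cite{CDW} & $2.96$\\
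Unit-demand, one bidder & $3$ \cite{JL} & $29/12<2.42$\\
\hline
\end{tabular}
\end{center}

\subsection{Additive Bidders}
Let $\srev$ be the revenue from running Myerson's auction on each item, and $\bvcg$ the revenue of VCG with optimal entry fees. The bound of~\cite{CDW} is $\rev\le 6\,\srev+2\,\bvcg$. We prove
\[
\rev\le \srev+\frac{\pi^2}{6}\,\bvcg .
\]
For one bidder this is a recent theorem of Huang~\cite{Huang}, and we use his entropy argument. Other bidders create two obstacles. First, that argument needs the bidder's VCG utility minus her actual utility to be monotone in her values. This fails once the VCG prices are positive, so we prove an inequality for arbitrary functions (Lemma~\ref{lem:iso}). Second, a BIC mechanism can earn revenue by giving items to bidders who are outbid. We show that this is worth at most the VCG revenue (Lemma~\ref{lem:under}). The entry-fee mechanism collects the VCG revenue on top of its fees, and the two terms cancel exactly.

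\subsection{Unit-Demand Bidders}
The analysis of~\cite{CDW} charges a bidder's non-favorite items to her second-highest value. We charge less, for two reasons. Her utility is at least any convex combination of the rents that she earns on individual items. Also, if she earns much rent on an item, then the item is effectively offered at a low price, which limits the revenue from selling it alone. These observations give the ratio $29/12$ for one bidder, even when the seller has production costs. We then let the costs stand for the value of keeping an item for later bidders.

\subsection{Related Work}
\paragraph{Approximation ratios.} For one additive bidder the ratio went from $6$~\cite{BILW} to $5.2$~\cite{MSL}, and in 2026 to $3$~\cite{GH} and $1+\pi^2/6$~\cite{Huang}. The last paper also proves a lower bound of $2.11$ and discusses concurrent work. For many additive bidders, Yao~\cite{Yao} obtained the first constant. For one unit-demand bidder the ratio was $4$~\cite{CHMS,CMS} until Jin and Lu~\cite{JL} proved $3$. They also showed that $3$ is tight for their pricing against the benchmark of~\cite{CMS,CDW}. We use a smaller benchmark and a larger family of prices. Our ratio for many unit-demand bidders is below the best previous ratio for one.

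\paragraph{Related techniques.} Using VCG prices as thresholds comes from~\cite{Yao,CDW}, and our term \textsc{Under} is that of~\cite{CDW} up to ties. The use of entropy tensorization, the function $h$ below, and the integral that gives $\pi^2/6$ are from~\cite{Huang}. The lattice step in Lemma~\ref{lem:iso} is in the style of Topkis~\cite{Topkis}. Reducing many bidders to one through an ex-ante relaxation is due to Alaei~\cite{Alaei}; see~\cite{CRTT} for item pricing. Our threshold and our time-dependent prices adapt arguments for prophet inequalities~\cite{KW,EHKS}.

\medskip\noindent\textbf{Organization.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:rent} proves three inequalities about a single bidder. Section~\ref{sec:single} treats one unit-demand bidder, and Section~\ref{sec:multi} proves the two main theorems.

\section{Preliminaries}\label{sec:prelim}
\noindent\textbf{Optimal Auction Design.} There are $n$ bidders and $m$ items. The values $t_{ij}\ge0$ are mutually independent. As in~\cite{CDW}, each has a finite support $T_{ij}$, and $T_i=\times_jT_{ij}$. With additive bidders, each item is allocated at most once. With unit-demand bidders, the allocation is a matching. $\rev$ is the optimal revenue of a randomized mechanism that is BIC and Bayesian individually rational. We fix an optimal mechanism throughout.

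\medskip\noindent\textbf{Reduced Forms.} Let $x_{ij}(t_i)$ be the interim probability that bidder $i$ receives item $j$, and $p_i(t_i)$ her interim payment. Extend her utility to all $t\in\R_+^m$ by
\[
u_i(t)=\max\Big\{0,\ \max_{t'\in T_i}\big(x_i(t')\cdot t-p_i(t')\big)\Big\}.
\]
This function is nonnegative, nondecreasing and $1$-Lipschitz in each coordinate. For $t\in T_i$ and $t'\in\R_+^m$, the incentive constraints give
\begin{equation}\label{eq:ic}
u_i(t)=x_i(t)\cdot t-p_i(t),\qquad u_i(t')\ge u_i(t)+x_i(t)\cdot(t'-t).
\end{equation}
In particular, $x_{ij}$ is nondecreasing in $t_{ij}$.

\medskip\noindent\textbf{Simple Mechanisms.} For additive bidders, order the bids on each item by value and then by bidder index, and write $\prec$ for this strict order. The VCG auction runs a second-price auction on each item and earns $\vcg$. In the entry-fee version, each bidder is quoted a fee that depends only on the other bids. She either pays it and takes her VCG outcome, or gets and pays nothing. With optimal fees the revenue is $\bvcg$. Ronen's lookahead auction~\cite{Ronen} offers an item to its top bidder at the best price among the values with which she would be on top. Let $\la$ be its revenue summed over items. It is truthful, so $\la\le\srev$ by~\cite{Myerson}.

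For unit-demand bidders, a \emph{posted-price mechanism} fixes an order of the bidders and a price in $[0,\infty]$ for each bidder and item. Each bidder in turn buys the unsold item of largest utility, if that utility is nonnegative. Ties go to the item of lowest index. All these mechanisms are deterministic and dominant-strategy truthful.

\medskip\noindent\textbf{Two Standard Inequalities.} Let $\xi,\xi'$ be functions of independent real variables $t_1,\dots,t_m$. \emph{Harris's inequality} says that $\E[\xi\xi']\ge\E[\xi]\,\E[\xi']$ if both functions are nondecreasing. For $\xi\ge0$, put $\Ent(\xi)=\E[\xi\ln\xi]-\E[\xi]\ln\E[\xi]$. \emph{Tensorization} says that $\Ent(\xi)\le\sum_j\E[\Ent_j(\xi)]$, where $\Ent_j$ is taken over $t_j$ with $t_{-j}$ fixed. Both are in~\cite{BLM}.

\section{Bounding Information Rents}\label{sec:rent}
Fix a bidder and drop the subscript $i$. Given thresholds $P\in\R_+^m$, define
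\[
Z_j=(t_j-P_j)^+,\qquad t^j=(\min\{t_j,P_j\},t_{-j}),\qquad \Delta_j(t)=u(t)-u(t^j).
\]
We think of $\Delta_j$ as the rent that the bidder earns on item $j$ above its threshold. Clearly $0\le\Delta_j\le u$, and $\Delta_j=0$ when $t_j\le P_j$.

\subsection{One Item at a Time}
The first lemma is the usual description of a monotone allocation as a mixture of prices.

\begin{lemma}\label{lem:mix}
Fix $t_{-j}$. Let $a_1<\dots<a_k$ be the $k$ largest elements of $T_j$, and suppose $a_1\ge P_j$. There are $\mu_1,\dots,\mu_k\ge0$ with $\sum_l\mu_l\le1$ such that, for $t_j\in\{a_1,\dots,a_k\}$,
\[
x_j(t)=\sum_l\mu_l\,\I[t_j\ge a_l],\qquad \Delta_j(t)\ge\sum_l\mu_l\,(t_j-a_l)^+.
\]
\end{lemma}
\begin{proof}
Suppress $t_{-j}$. Put $\mu_1=x_j(a_1)$ and $\mu_l=x_j(a_l)-x_j(a_{l-1})$ for $l>1$. By monotonicity of $u$ and~\eqref{eq:ic},
\[
\Delta_j(a_d)\ge u(a_d)-u(a_1)\ge\sum_{l<d}x_j(a_l)(a_{l+1}-a_l)=\sum_{l\le d}\mu_l(a_d-a_l).\qedhere
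\]
\end{proof}

The next lemma is used only for unit-demand bidders. When $\ell=0$, it just says that the price $\theta$ earns at most the monopoly revenue.

\begin{lemma}\label{lem:scalar}
Let $W\ge0$ satisfy $z\Pr[W\ge z]\le r$ for all $z>0$. Let $y>0$, and let $\ell:(0,\infty)\to[0,y]$ be continuous and nondecreasing, with $\ell(z)/z$ nonincreasing and at most $1$. Then for every $\theta>0$,
\[
\E\left[\left(\theta\Big(1-\frac{\ell(W)}{W}\Big)+\frac{\ell(W)^2}{2y}\right)\I[W\ge\theta]\right]\le r.
\]
\end{lemma}
\begin{proof}
Assume $r>0$. The integrand is a nonnegative, nondecreasing function of $W$. Also, $W$ is stochastically dominated by the density $r/z^2$ on $[r,\infty)$. So the expectation is at most $r(1-D(\theta))$, where
\[
D(\theta)=\theta\int_\theta^\infty\frac{\ell(z)}{z^3}\,dz-\int_\theta^\infty\frac{\ell(z)^2}{2yz^2}\,dz.
\]
For $z\ge\theta$ we have $\ell(z)\le\min\{z\ell(\theta)/\theta,\,y\}$. Integrating this bound gives
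\[
\int_\theta^\infty\frac{\ell(z)}{z^3}\,dz\le\frac{\ell(\theta)}{\theta^2}-\frac{\ell(\theta)^2}{2y\theta^2},
\]
which says exactly that $D'(\theta)\le0$. Since $D$ tends to $0$ at infinity, $D\ge0$.
\end{proof}

\subsection{All Items at Once}
For $g:T\to\R$, define the expected upward variation
\[
\partial g=\sum_j\ \sum_{a\in T_j,\ a>\min T_j}\Pr[t_j\ge a]\cdot\E_{t_{-j}}\big[(g(a,t_{-j})-g(a^-,t_{-j}))^+\big],
\]
where $a^-$ is the predecessor of $a$ in $T_j$. Also define the increasing function
\[
h(q)=q+(1-q)\ln(1-q)=\sum_{k\ge2}\frac{q^k}{k(k-1)}\qquad(0\le q\le1),
\]
with $h(1)=1$. The point of the next lemma is that $g$ need not be monotone.

\begin{lemma}\label{lem:iso}
If $Z:T\to\R_+$ is nondecreasing and $g\le Z$, then $\E[g]-\partial g\le\int_0^\infty h(\Pr[Z>s])\,ds$.
\end{lemma}
\begin{proof}
For $A\subseteq T$, put $F(A)=\Pr[A]-\partial\I_A$. We have $\E[g]\le\int_0^\infty\Pr[g>s]\,ds$ and $\partial g\ge\int_0^\infty\partial\I_{\{g>s\}}\,ds$. Moreover, $\{g>s\}$ is contained in the upward-closed set $\{Z>s\}$. So it suffices to prove $F(A)\le h(\Pr[B])$ whenever $A\subseteq B$ and $B$ is upward-closed. We may take $A$ to maximize $F$ among subsets of $B$, and to be maximal under inclusion among the maximizers.

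\emph{Step 1: $A$ is upward-closed.} Fix $j$. Let $a_1<a_2<\cdots$ be the elements of $T_j$, with probabilities $f_1,f_2,\ldots>0$. Let $A_l=\{t_{-j}:(a_l,t_{-j})\in A\}$. Then
\[
F(A)=\sum_lf_l\,F'(A_l)-\sum_{l\ge2}\Pr[t_j\ge a_l]\cdot\Pr[A_l\setminus A_{l-1}],
\]
where $F'$ is the same functional on the remaining coordinates. It is supermodular, being a measure minus a directed cut function.

Obtain $A^{\cup,l}$ from $A$ by replacing $A_k$ with $A_k\cup A_l$ for all $k>l$. Obtain $A^{\cap,l}$ by replacing $A_k$ with $A_k\cap A_l$ for all $k<l$. Both sets lie in $B$, and neither operation enlarges any difference $A_k\setminus A_{k-1}$. Hence
\begin{align*}
\sum_lf_l&\big(F(A^{\cup,l})+F(A^{\cap,l})-2F(A)\big)\\
&\ge\sum_{l<k}f_lf_k\big(F'(A_k\cup A_l)+F'(A_k\cap A_l)-F'(A_k)-F'(A_l)\big)\ \ge\ 0.
\end{align*}
As $A$ is a maximizer, so is every $A^{\cup,l}$. Maximality gives $A^{\cup,l}=A$, that is, $A_l\subseteq A_k$ for $l<k$.

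\emph{Step 2: entropy.} Let $q=\Pr[A]$ and $\xi=1-\I_A$, so that $\Ent(\xi)=-(1-q)\ln(1-q)$. Fix $j$ and $t_{-j}$, and let $q'$ be the conditional probability of $A$. If $q'=1$, then $\Ent_j(\xi)=0$. Otherwise, by Step 1, this line contributes exactly $q'$ to $\partial\I_A$, while $\Ent_j(\xi)=-(1-q')\ln(1-q')\le q'$. Tensorization now gives $\Ent(\xi)\le\partial\I_A$. Thus $F(A)\le h(q)\le h(\Pr[B])$.
\end{proof}

\section{Warm Up: A Single Unit-Demand Bidder}\label{sec:single}
We keep one bidder fixed and assume $\sum_jx_j(t)\le1$. Suppose that item $j$ costs the seller $\beta_j\ge0$. The mechanism's profit from this bidder is $Q(\beta)=\E[p(t)-\beta\cdot x(t)]$. The profit of an item pricing is likewise the expected price minus cost of the item bought.

\begin{theorem}\label{thm:single}
For every $\beta\in\R_+^m$, some item pricing $q\ge\beta$ has profit at least $\frac{12}{29}Q(\beta)$. In particular, item pricing is a $29/12$-approximation to $\rev$ for one unit-demand bidder.
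\end{theorem}

We may assume $Q(\beta)>0$. Put $\tau=\frac{12}{29}Q(\beta)$, and suppose for the rest of the section that every pricing $q\ge\beta$ has profit less than $\tau$. Use the thresholds $P_j=\beta_j+\tau$, and let $r_j=\max_{z>0}z\Pr[Z_j\ge z]$. Write $Z_{(1)}\ge Z_{(2)}\ge\cdots$ for the sorted $Z_j$, padded with zeros.

\begin{lemma}\label{lem:prices}
We have $\sum_jr_j<\tau$, and $\Pr[Z_{(1)}\ge z]\le\tau/(\tau+z)$ for all $z>0$.
\end{lemma}
\begin{proof}
Price item $j$ at $P_j+z_j$, where $z_j$ attains $r_j$ (or $z_j=\infty$ if $r_j=0$). Let $\rho$ be the probability of no sale. Every sale earns at least $\tau$. Item $j$ is the only one whose value reaches its price with probability at least $\rho\Pr[Z_j\ge z_j]$. So the profit is at least $(1-\rho)\tau+\rho\sum_jr_j$, which proves the first claim. For the second, the prices $P_j+z$ earn $(\tau+z)\Pr[Z_{(1)}\ge z]$.
\end{proof}

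\paragraph{The Benchmark.} Reading $0/0$ as $0$, define
\[
\lambda=\max\left\{\frac{Z_{(1)}Z_{(2)}}{Z_{(1)}+Z_{(2)}},\ Z_{(3)}\right\},\qquad \Phi=\lambda-\frac{\lambda^2}{2Z_{(1)}}.
\]
Note that $\lambda\le Z_{(2)}$. Both $\lambda$ and $\Phi$ are continuous, nondecreasing and homogeneous of degree one in $(Z_{(1)},Z_{(2)},Z_{(3)})$.

\begin{lemma}\label{lem:bench}
$Q(\beta)\le\tau+\sum_jr_j+\E[\Phi]$.
\end{lemma}
\begin{proof}
Put $\ell_j=\min\{Z_j,\lambda\}$ and $\omega_j=1-\ell_j/Z_j$, with $\omega_j=0$ if $Z_j=0$. Only the two largest coordinates can have positive weight $\omega_j$. If both do, then their weights sum to $2-\lambda(1/Z_{(1)}+1/Z_{(2)})\le1$. So $\sum_j\omega_j\le1$, and therefore $u\ge\sum_j\omega_j\Delta_j$. Since $\sum_jx_j\le1$,
\begin{equation}\label{eq:ud}
p-\beta\cdot x=\sum_jx_j(t_j-\beta_j)-u\le\tau+\sum_j(x_jZ_j-\omega_j\Delta_j).
\end{equation}

Fix $j$ and $t_{-j}$, and let $y_j=\max_{k\ne j}Z_k$. Apply Lemma~\ref{lem:mix} to the values above $P_j$, and put $\theta_l=a_l-P_j>0$. Using $Z_j-\omega_j(Z_j-\theta_l)=\ell_j+\theta_l\omega_j$, we get
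\[
x_jZ_j-\omega_j\Delta_j\le x_j\Big(\ell_j-\frac{\ell_j^2}{2y_j}\Big)+\sum_l\mu_l\Big(\theta_l\omega_j+\frac{\ell_j^2}{2y_j}\Big)\I[Z_j\ge\theta_l].
\]
As a function of $Z_j$, the quantity $\ell_j$ is nondecreasing and at most $y_j$. The ratio $\ell_j/Z_j$ is nonincreasing, because $\lambda$ is monotone and homogeneous. So by Lemma~\ref{lem:scalar}, the last sum has expectation at most $r_j$ over $t_j$. (If $y_j=0$, then $\ell_j=0$ and this is immediate.)

Finally, $y_j\le Z_{(1)}$ and $\ell_j\le\lambda\le Z_{(1)}$ imply $\ell_j-\ell_j^2/(2y_j)\le\Phi$. Substitute into~\eqref{eq:ud} and use $\sum_jx_j\le1$ once more.
\end{proof}

\begin{lemma}\label{lem:phi}
$\E[\Phi]\le\frac5{12}\tau$.
\end{lemma}
\begin{proof}
Scale so that $\tau=1$. Let $N_j(z)=-\ln\Pr[Z_j\le z]$. Then $Z_j$ is distributed as the largest point ($0$ if there is none) of a Poisson process on $(0,\infty)$ with $N_j(z)$ expected points above $z$. Take these processes independent. The $k$-th largest point of their union is at least $Z_{(k)}$.

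By Lemma~\ref{lem:prices}, $\sum_jN_j(z)\le\ln(1+1/z)$. Generate the union from the arrival times $\Gamma_1<\Gamma_2<\cdots$ of a unit-rate Poisson process, by inverting $\sum_jN_j$. Its $k$-th largest point is then at most $1/\eta_k$, where $\eta_k=e^{\Gamma_k}-1$. By monotonicity of $\Phi$, we may assume $Z_{(k)}=1/\eta_k$ for $k\le3$. The $\eta_k$ form a Poisson process of intensity $d\eta/(1+\eta)$, which has no point in $(0,Y)$ with probability $1/(1+Y)$.

Now $\Phi=\int_0^\lambda(1-s\eta_1)\,ds$ and $1/\lambda=\min\{\eta_1+\eta_2,\eta_3\}\ge\eta_2$. Write this integral as the integral up to $1/\eta_2$ minus the integral from $\lambda$ to $1/\eta_2$. Substituting $s=1/Y$ in the latter gives $\E[\Phi]=I_1-I_2$, where
\[
I_1=\E\Big[\frac1{\eta_2}-\frac{\eta_1}{2\eta_2^2}\Big],\qquad
I_2=\int_0^\infty\E\Big[\Big(1-\frac{\eta_1}Y\Big)\I\big[\eta_2<Y\le\min\{\eta_1+\eta_2,\eta_3\}\big]\Big]\frac{dY}{Y^2}.
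\]
The pair $(\eta_1,\eta_2)$ has density $(1+a)^{-1}(1+b)^{-2}$ on $0<a<b$. Integrating out $a$,
\[
I_1=\int_0^\infty\frac{(2b+1)\ln(1+b)-b}{2b^2(1+b)^2}\,db=\left[-\frac{\ln(1+b)}{2b(1+b)}\right]_0^\infty=\frac12.
\]
The event in $I_2$ says that $(0,Y)$ contains exactly two points $aY$ and $bY$, with $(a,b)$ in the triangle $S=\{1-b\le a<b<1\}$. By the AM--GM inequality,
\[
I_2=\iint_S(1-a)\int_0^\infty\frac{dY}{(1+Y)(1+aY)(1+bY)}\,da\,db\ \ge\ \frac32\iint_S\frac{1-a}{1+a+b}\,da\,db.
\]
Direct integration gives $\iint_S(1-a)=\frac18$ and $\iint_S(1-a)(1+a+b)=\frac9{32}$. By Cauchy--Schwarz, $I_2\ge\frac32\cdot\frac1{64}\cdot\frac{32}9=\frac1{12}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Lemmas~\ref{lem:prices}, \ref{lem:bench} and~\ref{lem:phi} give $Q(\beta)<(2+\frac5{12})\tau=Q(\beta)$, a contradiction.
\end{proof}

\section{Multiple Bidders}\label{sec:multi}
We now prove the two main results.

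\begin{theorem}\label{thm:add}
For any number of additive bidders,
\[
\rev\le\la+\frac{\pi^2}6\bvcg\le\Big(1+\frac{\pi^2}6\Big)\max\{\srev,\bvcg\}.
\]
\end{theorem}

\begin{theorem}\label{thm:ud}
For any number of unit-demand bidders, some posted-price mechanism earns at least $\rev/2.96$. If the order of the bidders is prescribed, some posted-price mechanism earns at least $\frac{12}{41}\rev$.
\end{theorem}

A deterministic truthful mechanism for unit-demand bidders earns at most $\copies$, the optimal revenue when each bidder--item pair is a separate agent~\cite{CHMS}. So Theorem~\ref{thm:ud} also improves the bound $\rev\le4\,\copies$ of~\cite{CDW} to $\rev\le2.96\,\copies$.

\subsection{Additive Bidders}
Draw two independent profiles $t$ and $v$. For bidder $i$, use the thresholds $P_{ij}=\max_{k\ne i}v_{kj}$, which are $0$ if $n=1$. Let $\chi_{ij}$ indicate that $t_{ij}\succ v_{kj}$ for all $k\ne i$. Thus $\chi_{ij}=1$ implies $t_{ij}\ge P_{ij}$, and $\chi_{ij}=0$ implies $t_{ij}\le P_{ij}$. From $p_i=x_i\cdot t_i-u_i$ we get the identity
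\begin{align*}
\rev={}&\sum_{i,j}\E\big[(1-\chi_{ij})\,x_{ij}(t_i)\,t_{ij}\big]&&(\textsc{Under})\\
&+\sum_{i,j}\E\big[\chi_{ij}\,x_{ij}(t_i)\,t_{ij}-\Delta_{ij}(t_i)\big]&&(\textsc{Single})\\
&+\sum_i\E\Big[\sum_j\Delta_{ij}(t_i)-u_i(t_i)\Big].&&(\textsc{Surplus})
\end{align*}
The three terms have simple meanings.
\begin{itemize}
\item \textsc{Under} is the value allocated to bidders who would be outbid in VCG.
\item \textsc{Single} is the value allocated to top bidders, less the rent on each item taken alone.
\item \textsc{Surplus} is the rent that the seller saves by selling items together.
\end{itemize}

\paragraph{Analyzing \textsc{Single}:} This term is covered by the lookahead auction.

\begin{lemma}\label{lem:single}
$\textsc{Single}\le\la$.
\end{lemma}
\begin{proof}
Fix $i$, $j$, $v_{-i}$ and $t_{i,-j}$. Apply Lemma~\ref{lem:mix} to the values $a_l$ at which $\chi_{ij}=1$. The summand vanishes at all other values. So its expectation over $t_{ij}$ is at most
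\[
\sum_l\mu_l\,a_l\Pr[t_{ij}\ge a_l]\le\max_la_l\Pr[t_{ij}\ge a_l],
\]
where an empty maximum is $0$. The right side is bidder $i$'s expected payment for item $j$ in the lookahead auction against $v_{-i}$.
\end{proof}

\paragraph{Analyzing \textsc{Surplus}:} Here we gain a negative term, which will pay for \textsc{Under}.

\begin{lemma}\label{lem:surplus}
$\textsc{Surplus}\le\frac{\pi^2}6\bvcg-\vcg$.
\end{lemma}
\begin{proof}
Fix $i$ and $v_{-i}$, and drop the subscript $i$. In VCG, the bidder's utility is $Z=\sum_jZ_j$ and her payment is $C=\sum_jP_j\chi_j$. Let $g=Z-u$, a function on $\R_+^m$ with $g\le Z$. Since $g(t)-g(t^j)=Z_j-\Delta_j$,
\[
\sum_j\Delta_j(t)-u(t)=g(t)-\sum_j\big(g(t)-g(t^j)\big).
\]
In coordinate $j$, the function $g$ is nonincreasing on $[0,P_j]$ and nondecreasing on $[P_j,\infty)$. So the upward steps of $g$ between consecutive elements of $T_j$, up to $t_j$, total at most $g(t)-g(t^j)$. Taking expectations gives $\partial g\le\sum_j\E[g(t)-g(t^j)]$. By Lemma~\ref{lem:iso},
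\begin{equation}\label{eq:surplus}
\E\Big[\sum_j\Delta_j-u\Big]\le\int_0^\infty h(\Pr[Z>s])\,ds.
\end{equation}

Let $V=\E[C]$. Let $B=\max_{e\ge0}\E[(e+C)\I[Z\ge e]]$ be the bidder's expected total payment under the best entry fee. Both $C$ and $Z$ are nondecreasing in $t$, so Harris's inequality gives
\[
(e+V)\Pr[Z\ge e]\le B\qquad\text{for all }e\ge0.
\]
In particular, $B\ge V$. The right side of~\eqref{eq:surplus} is therefore at most
\[
\int_V^\infty h\big(\min\{1,B/s\}\big)\,ds=B-V+B\sum_{k\ge2}\frac1{k(k-1)^2}=\frac{\pi^2}6B-V.
\]
Averaging over $v_{-i}$ and summing over $i$ turns $B$ into $\bvcg$ and $V$ into $\vcg$.
\end{proof}

\paragraph{Analyzing \textsc{Under}:} The difficulty is that the allocation depends on $t$, while the competing bids come from $v$. The next proposition moves the comparison back into one profile.

\begin{proposition}\label{prop:decouple}
Let $X_1,\dots,X_n$ be independent bids with finite supports, and let $(Y_1,\dots,Y_n)$ be an independent copy. Let $L$ be the largest value of a bid $X_i$ such that $X_i\prec Y_k$ for some $k\ne i$, or $0$ if there is none. Then $L$ is stochastically dominated by the second-highest value among the $X_i$.
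\end{proposition}
\begin{proof}
Fix $s\ge0$, and call a bid \emph{high} if its value exceeds $s$. A bid $y$ consists of a value and an owner $o(y)$; let $f(y)=\Pr[X_{o(y)}=y]$. For a high bid $y$ and $k\ne o(y)$, put
\[
a_k=\Pr[X_k\text{ is not high}],\qquad b_k(y)=\Pr[X_k\text{ is high and }X_k\prec y],\qquad c_k(y)=\Pr[X_k\succ y].
\]
These three numbers sum to $1$. Let $H$ be the event that at least two of the $X_i$ are high. We must show $\Pr[L>s]\le\Pr[H]$.

Let $E_1$ be the event that the lowest high bid among the $X_i$ exists and lies below some $Y_k$ of another bidder. Let $E_2=\{L>s\}\setminus E_1$. Summing over the lowest high bid $y$, with all products over $k\ne o(y)$,
\begin{align*}
\Pr[H]&=\sum_yf(y)\Big(\prod_k(a_k+c_k(y))-\prod_ka_k\Big),\\
\Pr[E_1]&=\sum_yf(y)\prod_k(a_k+c_k(y))\cdot\Big(1-\prod_k(1-c_k(y))\Big).
\end{align*}
As $(a+c)(1-c)=a+bc$ whenever $a+b+c=1$,
\begin{equation}\label{eq:slack}
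\Pr[H]-\Pr[E_1]=\sum_yf(y)\Big(\prod_{k\ne o(y)}\big(a_k+b_k(y)c_k(y)\big)-\prod_{k\ne o(y)}a_k\Big).
\end{equation}

Now suppose that $E_2$ occurs, and let $z=X_i$ be the lowest high bid. Then $Y_k\prec z$ for all $k\ne i$. So $L>s$ forces $Y_i$ to lie above a high bid of another bidder. Hence there is a second-lowest high bid $y=X_l$, and $Y_i\succ y$. The probability that $E_2$ occurs with a given pair $z\prec y$ is thus at most
\[
f(y)f(z)\,c_i(y)\prod_{k\ne i,l}(a_k+c_k(y))(a_k+b_k(z))\ \le\ f(y)f(z)\,c_i(y)\prod_{k\ne i,l}\big(a_k+b_k(z)c_k(y)\big).
\]
The inequality uses $a_k+b_k(z)+c_k(y)\le1$.

Fix $y$, and sweep upward through the high bids $z\prec y$ not owned by $l$. Track the product $\prod_{k\ne l}(a_k+b_k\,c_k(y))$, where $b_k$ is the mass of bidder $k$'s high bids passed so far. Passing a bid $z$ of bidder $i$ raises $b_i$ by $f(z)$. So it raises the product by
\[
f(z)\,c_i(y)\prod_{k\ne i,l}\big(a_k+b_k(z)c_k(y)\big).
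\]
The sum over $z$ therefore telescopes to the $y$-th term of~\eqref{eq:slack}. This gives $\Pr[E_2]\le\Pr[H]-\Pr[E_1]$, as required.
\end{proof}

\begin{lemma}\label{lem:under}
$\textsc{Under}\le\vcg$.
\end{lemma}
\begin{proof}
Let $\hat x_{ij}(t)$ be the ex-post allocation probabilities. Since $\chi_{ij}$ does not depend on $t_{-i}$, item $j$ contributes $\E[\sum_i\hat x_{ij}(t)(1-\chi_{ij})t_{ij}]$ to \textsc{Under}. We have $\sum_i\hat x_{ij}(t)\le1$. So this contribution is at most $\E[L]$, where $L$ is as in Proposition~\ref{prop:decouple} with $X_i=t_{ij}$ and $Y_i=v_{ij}$. By that proposition, $\E[L]$ is at most the second-price revenue from item $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Add Lemmas~\ref{lem:single}, \ref{lem:surplus} and~\ref{lem:under}, and use $\la\le\srev$.
\end{proof}

\subsection{Unit-Demand Bidders}
Write $\alpha=29/12$ and $|\beta|=\sum_j\beta_j$. Each item is allocated at most once, so for every $\beta\in\R_+^m$,
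\begin{equation}\label{eq:exante}
\rev\le|\beta|+\sum_iQ_i(\beta).
\end{equation}
Let $q^i(\beta)\ge\beta$ be the pricing that Theorem~\ref{thm:single} provides for bidder $i$. Let $\gamma_{ij}(\beta)\ge0$ be its expected profit from item $j$ when all items are available. Thus $|\gamma_i(\beta)|\ge Q_i(\beta)/\alpha$.

Suppose that bidder $i$ is offered these prices on a random set $S$ of items, independent of $t_i$. If she would buy $j$ from the full set, then she buys it from any $S$ containing $j$. So her expected payment for $j$ is at least
\begin{equation}\label{eq:pay}
\beta_j\Pr[i\text{ buys }j]+\gamma_{ij}(\beta)\Pr[j\in S].
\end{equation}

\begin{lemma}\label{lem:fixed}
For the order $1,\dots,n$, some posted-price mechanism earns at least $\rev/(1+\alpha)$.
\end{lemma}
\begin{proof}
Put $\beta^n=0$ and $\beta^{i-1}=\beta^i+\gamma_i(\beta^i)$, and offer bidder $i$ the prices $q^i(\beta^i)$. Fix $j$, and let $s_i$ be the probability that $j$ is unsold after bidder $i$, with $s_0=1$. By~\eqref{eq:pay}, item $j$ earns at least
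\[
\sum_i\Big(\beta^i_j(s_{i-1}-s_i)+(\beta_j^{i-1}-\beta_j^i)s_{i-1}\Big)=\beta^0_j.
\]
Each $Q_i$ is nonincreasing in $\beta$. So~\eqref{eq:exante} gives $\rev\le|\beta^0|+\sum_iQ_i(\beta^i)\le(1+\alpha)|\beta^0|$.
\end{proof}

\begin{lemma}\label{lem:random}
For every integer $K>n$, some posted-price mechanism earns at least $(1-n/K)(1-e^{-1/\alpha})\rev$.
\end{lemma}
\begin{proof}
Put $\beta^K=0$ and $\beta^{k-1}=\beta^k+\frac1K\sum_i\gamma_i(\beta^k)$. By~\eqref{eq:exante},
\[
\rev-|\beta^{k-1}|\le\Big(1-\frac1{\alpha K}\Big)\big(\rev-|\beta^k|\big),
\]
and so $|\beta^0|\ge(1-e^{-1/\alpha})\rev$.

Assign each bidder an independent uniform slot in $\{1,\dots,K\}$. Serve the slots in increasing order, and the bidders within a slot by index. Offer bidder $i$ the prices $q^i(\beta^k)$ if her slot is $k$. Fix $j$, and let $s_k$ be the probability that $j$ is unsold after slot $k$, with $s_0=1$.

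Deleting a bidder can only enlarge the unsold set at every later time. Indeed, if $S\subseteq S'$ and some bidder buys an item from $S'$, then either that item is not in $S$ or she buys it from $S$ too. So the inclusion survives her turn. Now condition on bidder $i$ having slot $k$. The first $k-1$ slots run as if she were deleted, so they leave $j$ unsold with probability at least $s_{k-1}$. Another bidder shares her slot with probability at most $n/K$. Hence she finds $j$ unsold with probability at least $s_{k-1}-n/K$.

By~\eqref{eq:pay}, item $j$ earns at least
\[
\sum_k\Big(\beta_j^k(s_{k-1}-s_k)+(\beta^{k-1}_j-\beta^k_j)\big(s_{k-1}-\tfrac nK\big)\Big)=\Big(1-\frac nK\Big)\beta^0_j.
\]
Some fixed assignment of slots earns at least the average, and it defines a posted-price mechanism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ud}]
We have $1/(1-e^{-12/29})<2.952$, so Lemma~\ref{lem:random} with large $K$ gives the first claim. Lemma~\ref{lem:fixed} gives the second, as $1+\alpha=41/12$.
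\end{proof}

\section{Conclusion}
For additive bidders, the best known guarantee no longer depends on whether there is one bidder or many. We have not determined the optimal constant. By Theorem~\ref{thm:add} and the single-bidder example of~\cite{Huang}, it lies between $2.11$ and $1+\pi^2/6$. Any improvement of Theorem~\ref{thm:add} would also improve the single-bidder record.

For unit-demand bidders, our ratios for one bidder and for many still differ, and we do not claim that either is tight. The best lower bound that we know for one bidder is $1+(\ln2)/5$~\cite{CMS}.

\end{document}
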